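\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\td}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{The small digits conjecture for prime bases, up to a factor of eight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $p_1,\ldots,p_r$ be distinct primes and suppose that $\sum\log_{p_i}(p_i/h_i)<1$. Bloom and Croot conjectured that infinitely many integers have every base $p_i$ digit less than $h_i$, for all $i$ at once. We prove this with $8h_i$ in place of $h_i$ whenever the numbers $1/\log p_i$ are linearly independent over $\Q$, which is the case for all pairs and almost all $r$-tuples of primes. For any other tuple we obtain the same conclusion apart from a bounded number of leading digits. In particular, infinitely many $\binom{2n}{n}$ have bounded $\{p_1,\ldots,p_r\}$-part as soon as $\sum 1/\log p_i\leq 1/4$.
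\end{abstract}
\maketitle

A well-known problem of Graham asks whether $\binom{2n}{n}$ is coprime to $105$ for infinitely many $n$. By Kummer's theorem, the exponent of $p$ in $\binom{2n}{n}$ is the number of carries in the base $p$ addition $n+n$. One is therefore looking for integers whose digits lie in the lower half of their range in each of the bases $3$, $5$ and $7$.

An integer of size $N$ has all its base $p$ digits below $h$ with probability about $N^{-\log_p(p/h)}$. Following Pomerance \cite{Po}, Bloom and Croot \cite{BC} proposed that different bases behave independently. For prime bases their conjecture reads as follows.

\begin{conjecture}[Bloom and Croot]\label{conj}
Let $p_1,\ldots,p_r$ be distinct primes and let $1\leq h_i\leq p_i$ be integers with
\begin{equation}\label{eq-cond}
\sum_{1\leq i\leq r}\log_{p_i}(p_i/h_i)<1.
\end{equation}
Then there are infinitely many $n$ whose base $p_i$ digits are all $<h_i$, for every $i$.
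\end{conjecture}

We keep the hypothesis \eqref{eq-cond} exactly as it is, and lose an absolute constant factor in the size of the digits.

\begin{theorem}\label{th-main}
Let $p_1,\ldots,p_r$ be distinct primes and let $1\leq h_i\leq p_i$ be integers satisfying \eqref{eq-cond}.
\begin{enumerate}
\item If $1/\log p_1,\ldots,1/\log p_r$ are linearly independent over $\Q$, then there are infinitely many $n$ whose base $p_i$ digits are all $<8h_i$, for every $i$.
\item In all cases there are a constant $C$ and infinitely many $n$ such that, for every $i$, all base $p_i$ digits of $n$ other than the $C$ leading ones are $<8h_i$.
\end{enumerate}
\end{theorem}

Call a tuple of primes \emph{independent} if it satisfies the hypothesis of (1). Every pair is independent, and Schanuel's conjecture implies that every tuple is. Unconditionally, if $p_1,\ldots,p_{r-1}$ is independent, then so is $p_1,\ldots,p_r$ for all but at most $(r-2)^2$ choices of a new prime $p_r$ (see Appendix~\ref{app}).

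\begin{corollary}\label{cor}
Let $r\geq2$ and let $p_1,\ldots,p_r$ be distinct primes such that either $\sum 1/\log p_i\leq 1/4$ or $\min p_i\geq 17^r$. There is an infinite set of $n$ on which the $\{p_1,\ldots,p_r\}$-part of $\binom{2n}{n}$ is bounded. If the tuple is independent, then $\binom{2n}{n}$ is coprime to $p_1\cdots p_r$ for infinitely many $n$.
\end{corollary}

Indeed, take $h_i=\lfloor (p_i+1)/16\rfloor$. Then $p_i/h_i<e^4$ in the first case and $p_i/h_i<17$ in the second, so \eqref{eq-cond} holds.

\subsection*{On constants}
Conjecture~\ref{conj} predicts that $1/4$ and $17^r$ in Corollary~\ref{cor} can be replaced by about $1/\log 2$ and $2^r$. For thin digit sets the factor $8$ is negligible: if $c_i>0$ and $\sum c_i<1$, then Theorem~\ref{th-main} gives digits below $p_i^{1-c_i}$ once the primes are large in terms of the $c_i$. This is the full conjectured range of exponents. On the other hand, the theorem says nothing about $3$, $5$ and $7$, and Graham's problem itself remains open.

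\subsection*{Previous work}
Erd\H{o}s, Graham, Ruzsa, and Straus \cite{EGRS} proved the conclusion of Conjecture~\ref{conj} for two bases under the condition $\sum (h_i-1)/(p_i-1)\geq1$, which requires one of the digit sets to fill at least half of its range. Croot, Mousavi, and Schmidt \cite{CMS} treated any number of primes, allowing $\epsilon\log n$ large digits and taking the primes large in terms of $r$ and $\epsilon$. Bloom and Croot \cite{BC} removed the dependence on $\epsilon$. They obtain all but $\epsilon\log n$ digits below $\kappa_ip_i$, provided that
\[\sum_{i}\log_{p_i}(320r^5/\kappa_i)<\frac{1}{2r},\]
and they also allow composite bases. For primes, Theorem~\ref{th-main} replaces $1/2r$ by $1$, the factor $320r^5$ by an absolute constant, and $\epsilon\log n$ by $0$ or $O(1)$.

Yu \cite{Yu} related such questions to radial projections of products of Cantor sets, where the independence of the $1/\log p_i$ also arises; our choice of leading digits follows this point of view. Lemma~\ref{lem-slice} below is a slicing estimate of the kind proved by Shmerkin \cite{Sh}, Wu \cite{Wu}, and Corso and Shmerkin \cite{CS}. Our main external tools are Keevash's recent proof of the additive basis conjecture \cite{Ke}, the Kelley--Meka theorem \cite{KM}, Evertse's inequality for sums of $S$-units \cite{Ev}, and Habegger's approximate form of the Pila--Wilkie theorem \cite{Ha}.

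\section*{Structure of the paper}
Section~\ref{sec-sketch} outlines the argument. Section~\ref{sec-tech} states three propositions and deduces Theorem~\ref{th-main}. The first proposition is proved in Sections~\ref{sec-fourier}--\ref{sec-slice}, the second in Section~\ref{sec-add}, and the third in Sections~\ref{sec-res} and~\ref{sec-few}. Section~\ref{sec-imp} discusses what is left open.

\section*{Notation and conventions}
We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and $\norm{t}$ is the distance from $t$ to $\Z$. We put $H=\{\xi\in\R^r:\sum\xi_i=0\}$ and let $\pi$ be the orthogonal projection onto $H$. Constants may depend on the $p_i$, the $h_i$, and previously fixed parameters. The letters $c$ and $C$ denote positive constants which may change from line to line. The parameter $X$ is chosen last and is sufficiently large.

Primes with $8h_i\geq p_i$ impose no condition and may be discarded, and the case $r\leq 1$ is trivial. Since \eqref{eq-cond} forces $h_i\geq2$, we assume throughout that $r\geq2$ and $16\leq 8h_i<p_i$.

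\section{Sketch of the proof}\label{sec-sketch}
We seek a real number $x$ with $\log x\asymp X$ such that the fractional parts of all the $x/p_i^a$ lie in prescribed intervals. There are about $X$ conditions, which we order by their level $a\log p_i$. As in \cite{BC,CMS}, we first work downwards in blocks. Fourier analysis gets us through a block of length $\asymp\log X$ unless powers of the $p_i$ nearly satisfy a linear equation whose coefficients have few non-zero digits. This happens for only $X^\eta$ blocks, with $\eta$ as small as we like.

The difficulty is to remove the last $X^\eta$ failures, since repairing one block destroys those below it. The first step works for \emph{every} choice of target intervals, so the set of attainable targets is fairly dense. By the Kelley--Meka theorem and the additive basis theorem, sums of three solutions then attain all targets outside a fixed set $Z$ of $X^{O(\eta)}$ conditions, while taking \emph{prescribed} values on $Z$. It is therefore enough to solve the conditions in $Z$ and ignore all others.

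For those we use the geometry of numbers. The subspace theorem shows that the approximate relations among the conditions in $Z$ have small rank. The additive basis theorem then lets us solve half of $Z$ without disturbing the other half, and we iterate.

The Fourier step costs a factor of $2$ in the size of the digits, and four solutions are added together. This accounts for the $8$.

\section{Main technical results}\label{sec-tech}
A \emph{slot} is a pair $j=(i,a)$ with $a\geq1$. Its modulus is $q_j=p_i^a$ and its \emph{level} is $\log q_j$. When the slot is clear we write $p,h$ for $p_i,h_i$. The digit of $\lfloor x\rfloor$ attached to $p^{a-1}$ is $\lfloor p\{x/q_j\}\rfloor$, so it is $<8h$ whenever
\begin{equation}\label{eq-goal}
\norm{x/q_j-4h/p}<4h/p.
\end{equation}
A \emph{target} $y$ assigns some $y_j\in\T$ to each slot. We say that $x$ \emph{matches} $y$ at $j$ if
\[\norm{x/q_j-y_j}\leq (h-\tfrac38)/p+O(1/X).\]
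If $y$ vanishes above level $M$, then choosing digits one at a time from the bottom gives integers $z_1,\ldots,z_r$ with
\begin{equation}\label{eq-round}
|z_i|\leq e^M\quad\text{and}\quad\norm{z_i/q_j-y_j}\leq 1/2p_i\quad\text{for all }j=(i,a).
\end{equation}
For real $M$ let $q_i(M)$ be the least power of $p_i$ which is $\geq e^M$, and let $w(M)$ be the vector with coordinates $e^M/q_i(M)\in(1/p_i,1]$. For $\xi\in H$ put
\[c_M(\xi)=\sum_i\sum_{a\in\Z:\ p_i^a<e^M}\norm{p_i^ae^{-M}\xi_i}^2.\]
Given parameters $\epsilon$ and $W$, we call $M$ \emph{$k$-sparse} if some $\xi\in H$ has $e^k\leq|\xi|<e^{k+1}$ and $c_M(\xi)\leq\epsilon k$. We call $M$ \emph{bad} if it is $k$-sparse for some integer $k\in[W/4r,2W]$.

\begin{proposition}\label{prop-local}
For every $\eta\in(0,1)$ one can choose $\epsilon>0$, a constant $k_0$, and a multiple $W$ of $4r$ with $\log X\leq W\ll\log X$, so that the following hold.
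\begin{enumerate}
\item The bad levels in $[0,2X]$ are covered by $X^\eta$ unit intervals.
\item For $k\leq 2W$, the $k$-sparse levels occupy a proportion $O(e^{-ck})$ of any interval of length at least $X^{1/2}$.
\item Let $k_0\leq k\leq W/4r$. Suppose that $M$ is not $k'$-sparse for any integer $k'\in[k,2W]$, and that none of $M,M-W,\ldots,M-sW$ is bad. If $y$ vanishes above level $M-3k$, then some $x=O(e^M)$ matches $y$ at every slot of level $\geq M-sW$. The implied constants do not depend on $k$ or $s$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop-lin}
Let $\eta\in(0,1)$ and $N\in[X,2X]$, and let $J$ be the set of slots of level at most $N$. There are a set $Z\subset J$ with $|Z|\leq X^{20\eta}$ and a point $y^0\in\T^J$ with the following property. If $y\in\T^J$ agrees with $y^0$ on $Z$, then some $|x|\leq 3e^N/X$ satisfies $\norm{x/q_j-y_j}\leq 3h/p$ for all $j\in J$.
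\end{proposition}

The third proposition involves obstructions at larger scales, defined using two constants $A$ and $B$. A \emph{scale} $k$ is always a power of $2$. A \emph{$k$-resonance at $u$} is a non-zero $v\in\Q^r$ such that the denominator of $v_i$ is a power of $p_i$ not exceeding $e^{u+2k}$, and
\[|v|\leq e^{k-u},\qquad |v_1+\cdots+v_r|\leq e^{-u-Bk/2}.\]
The level $M$ is \emph{exposed at scale $k$} if there is a $k$-resonance at some $u$ with $Bk\leq u\leq M\leq u+Ak$.

\begin{proposition}\label{prop-few}
There are constants $A$, $B$ and $\eta_0>0$ such that the following holds. Suppose that $M\in[X,2X]$ is not exposed at any scale $k\geq X^{1/2}/A$. Let $Z$ be a set of at most $X^{\eta_0}$ slots, all of level at most $M-X^{1/2}$. Then every target is matched on $Z$ by some $|x|\leq e^M/X$.
\end{proposition}

Given an integer $Q$, call a half-open interval $I$ \emph{safe} if none of its points is exposed at a scale $k\geq|I|/Q^2$. The next lemma is proved in Section~\ref{sec-res}.

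\begin{lemma}\label{lem-safe}
There is $Q\geq A$ with the following properties. The interval $[X,2X)$ is safe. If a safe interval of length at least $X^{1/2}$ is cut into $Q$ equal parts, then at least two parts other than the lowest are safe.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Suppose that we are given a safe interval of length at least $X^{3/4}$ and at most $X^{20\eta}$ points. By repeatedly passing to a safe part containing at most half of the points, we find a safe subinterval containing none. We fix $\eta\leq\eta_0/20$ so small that this loses at most a factor $X^{1/10}$ in length.

By Proposition~\ref{prop-local}(1) there is thus a safe $I\subset[X,2X)$, of length at least $X^{9/10}$, with no bad level. Take safe parts $I'$ and $I''$ of $I$, with $I'$ below $I''$. Apply Proposition~\ref{prop-lin} with $N=\min I''$ to obtain $Z$ and $y^0$. Inside $I'$ find a safe interval of length at least $X^{3/4}$ containing no level of $Z$, and continue subdividing until the length is below $X^{1/2}$. This gives $M_1\in I'$, not exposed at any scale $k\geq X^{1/2}/A$, such that $[M_1-X^{1/2},M_1]$ lies in $I'$ and contains no level of $Z$.

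\emph{The leading digits.} Let $k$ be a large constant. By Proposition~\ref{prop-local}(2), all but a proportion $O(e^{-ck})$ of the $M$ in the upper half of $I''$ are such that $M-k$ is not $k'$-sparse for any $k'\in[k,2W]$. For part (2) of the theorem take any such $M$ and put $x_*=e^M$.

For part (1) we choose more carefully. Let $Y$ be the random vector with
\[Y_i=\frac{4h_i}{p_i-1}+\sum_{a<0}d_{i,a}p_i^a,\]
where the $d_{i,a}$ are independent, each being the difference of two independent uniform elements of $\{0,\ldots,h_i-1\}$. Its support $K$ is a compact subset of $\prod(1/p_i,1)$. Let $\Omega$ be the open set of those $w\in\prod(1/p_i,1)$ with $\dist(\R w,K)<e^{-5k}$. By Lemma~\ref{lem-slice} below, applied with $g_i=-\log w_i$, the probability that $Y$ is within $O(e^{-5k})$ of any one line $\R w$ is at most $e^{-5k(r-1)+o(k)}$. So $K$ has at least $e^{5k(r-1)-o(k)}$ points with $e^{-5k}$-separated directions, and $\Omega$ has measure at least $e^{-o(k)}$. By independence and Weyl's theorem, $w(M)\in\Omega$ for a proportion at least $e^{-o(k)}$ of the $M$ in any long interval. For large $k$ we may therefore choose $M$ as above, and $x_*\asymp e^M$, so that
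\begin{equation}\label{eq-top}
(x_*/q_i(M))_{i}\text{ is within }e^{-5k}\text{ of }K.
\end{equation}

\emph{The remaining digits.} Put $y'_j=4h/p-y^0_j$ for $j\in Z$, and $y'_j=4h/p$ otherwise. Apply Proposition~\ref{prop-local}(3) at level $M-k$ to the target which equals $y'_j-x_*/q_j$ up to level $M-4k$ and vanishes above. Adding the result to $x_*$, we get $x_0=x_*+O(e^{M-k})$ which matches $y'$ at all levels in $[M_1,M-4k]$. Proposition~\ref{prop-few}, applied to the part of $Z$ below $M_1$, gives $|x_1|\leq e^{M_1}/X$ such that $x_0+x_1$ matches $y'$ on all of $Z$.

Let $x_2$ be given by Proposition~\ref{prop-lin} for the target equal to $y^0$ on $Z$ and to $4h/p-(x_0+x_1)/q_j$ on $J\setminus Z$. Then $x=x_0+x_1+x_2$ satisfies \eqref{eq-goal} at every slot of level at most $M-4k$. Since $x\asymp e^M$, the integer $n=\lfloor x\rfloor$ is as required in part (2).

Now assume \eqref{eq-top}. Then $0<x<q_i(M)$, so only the slots with $e^{M-4k}<q_j\leq q_i(M)$ remain to be checked. At these, $x_*/q_j$ is within $O(e^{-k})$ of $[\frac{3h+1}{p-1},\frac{5h-1}{p-1}]$ modulo $1$, and $x-x_*$ matches the zero target. Hence \eqref{eq-goal} holds there too.
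\end{proof}

\section{An application of Fourier analysis}\label{sec-fourier}
We prove Proposition~\ref{prop-local}(3), for any fixed $\epsilon>0$. We use two laws for a random base $p_i$ digit. The \emph{plain} law is that of $d_{i,a}$ above, and has Fourier transform
\[m_i(t)=\Big|\frac1{h_i}\sum_{0\leq d<h_i}e(dt)\Big|^2.\]
The \emph{lazy} law has transform $\tilde m_i=(1-\tau)m_i+\tau$. Its mass at $0$ is $\theta_i=(1-\tau)/h_i+\tau$. By \eqref{eq-cond} we can fix $\tau>0$ so that
\[\gamma=\sum_i\log_{p_i}(p_i\theta_i)<1.\]
A tilde will always indicate the lazy law. Both transforms are non-negative, and
\begin{equation}\label{eq-lazy}
m_i(t)\leq\big(1-\tau(1-m_i(t))\big)\tilde m_i(t)\leq e^{-c\norm{t}^2}\tilde m_i(t).
\end{equation}

Let $\mathcal G$ be the closure of the diagonal line in the torus $\prod\R/(\log p_i)\Z$. It is the whole torus if the primes are independent. For $g\in\mathcal G$ let $Y^g$ be the random vector with $Y^g_i=\sum d_{i,\lambda}e^\lambda$, where $\lambda$ runs over the negative reals congruent to $g_i$ and the digits are independent. The following is proved in Section~\ref{sec-slice}.

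\begin{lemma}\label{lem-slice}
For either law, $\mathbb P(|\pi Y^g-t|\leq e^{-k})\leq e^{-(r-1)k+o(k)}$ as $k\to\infty$, uniformly in $g\in\mathcal G$ and $t\in H$.
\end{lemma}

Write $Y^{M}$ for $Y^g$ with $g=(-M,\ldots,-M)$. The Fourier transform of $\pi Y^M$ is
\[\Phi_M(\xi)=\prod_i\prod_{p_i^a<e^M}m_i(p_i^ae^{-M}\xi_i)\qquad(\xi\in H).\]
Fix a smooth compactly supported probability density $\psi$ on $H$ with $\widehat\psi\geq0$. Let $D_M$ be the probability density with
\[\widehat{D_M}(\xi)=\Phi_M(\xi)\widehat\psi(e^{-W/2}\xi).\]
All the $D_M$ are supported in a fixed ball, whose volume we call $1/2c_0$. As $\widehat{D_M}\geq0$, the maximum of $D_M$ is at the origin. Thus $D_M(0)\geq\int D_M^2\geq2c_0$.

Testing against a dilate of $\psi$, Lemma~\ref{lem-slice} gives $\int_{|\xi|\leq e^{k}}\tilde\Phi_M\leq e^{o(k)}$. So if $M$ is not $k'$-sparse for any $k'\in[k,2W]$, then \eqref{eq-lazy} and the rapid decay of $\widehat\psi$ give
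\begin{equation}\label{eq-tail}
\int_{|\xi|\geq e^k}\widehat{D_M}(\xi)\td\xi\ll e^{-ck}.
\end{equation}
If also $k\geq k_0$, then Fourier inversion shows that
\begin{equation}\label{eq-start}
D_M(t)\geq\tfrac34D_M(0)-O(e^{-ck})\geq c_0\qquad\text{for }|t|\leq e^{-2k}.
\end{equation}

Let $b$ be the contribution to $\pi Y^M$ of the digits with $e^{M-W}\leq p_i^a<e^M$.

\begin{lemma}\label{lem-step}
If $M$ is not bad and $D_M(t)\geq c_0$, then $D_{M-W}(e^W(t-b))\geq c_0$ for some value of $b$.
\end{lemma}
\begin{proof}
Put $D=D_{M-W}$ and $G=D^2-c_0D$. Then $\widehat G(0)\geq c_0$ and $\int|G|\leq3\widehat G(0)$. Let $\Psi$ be the Fourier transform of $b$, so that $\Phi_M(\xi)=\Psi(\xi)\Phi_{M-W}(e^{-W}\xi)$. Since $G>0$ implies $D>c_0$, it is enough to show that
\[e^{(r-1)W}\,\mathbb E\,G(e^W(t-b))=\int_H\Psi(\xi)\widehat G(e^{-W}\xi)e(\xi\cdot t)\td\xi\]
is positive.

For $|\xi|<e^{W/4r}$ we have $\Psi(\xi)\widehat G(e^{-W}\xi)=\widehat G(0)\big(\widehat{D_M}(\xi)+O(e^{-W/2}|\xi|)\big)$. By \eqref{eq-tail}, this range contributes $\widehat G(0)(D_M(t)+o(1))$. The range $|\xi|>e^{2W}$ contributes $o(1)$, by the decay of $\widehat\psi$.

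In the middle range $c_M(\xi)\gg W$, because $M$ is not bad. Write $\widehat G=\widehat D*\widehat D-c_0\widehat D$ and put $G_+=\tilde D^2+c_0\tilde D$. From \eqref{eq-lazy} and $\norm{s+s'}^2\leq2\norm s^2+2\norm{s'}^2$ we get
\[\Psi(\xi)|\widehat G(e^{-W}\xi)|\leq e^{-cW}\tilde\Psi(\xi)\widehat{G_+}(e^{-W}\xi).\]
The right side is non-negative on all of $H$, and its integral is
\[e^{-cW}e^{(r-1)W}\,\mathbb E\,G_+(-e^W\tilde b).\]
The function $G_+$ has bounded support, and Lemma~\ref{lem-slice} gives $G_+\leq e^{o(W)}$. A second application of that lemma bounds the last display by $e^{-cW+o(W)}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}(3)]
Take $z$ as in \eqref{eq-round}, with $|z_i|\leq e^{M-3k}$. By \eqref{eq-start} we have $D_M(e^{-M}\pi z)\geq c_0$. Apply Lemma~\ref{lem-step} at the levels $M,M-W,\ldots,M-sW$. This produces finite sums $\beta_i=\sum_{p_i^a<e^M}d_{i,a}p_i^a$ with $|d_{i,a}|<h_i$ such that $|\pi(z-\beta)|\ll e^{M-(s+1)W}$. Put $x=z_1-\beta_1$. Then $x=z_i-\beta_i+O(e^{M-(s+1)W})$ for each $i$. At any slot of level $\geq M-sW$ we therefore have
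\[\norm{x/q_j-y_j}\leq\frac1{2p}+\frac{h-1}{p-1}+O(e^{-W})\leq\frac{h-3/8}{p}+O(1/X).\qedhere\]
\end{proof}

\section{Separation}\label{sec-sep}
We now show that $w(M)$ seldom comes close to a given hyperplane. We use the following case of Habegger's theorem \cite[Theorem 6]{Ha}. Let $\mathcal X\subset\R^d$ be closed and definable in $\R_{\mathrm{an}}$, and let $\eta>0$. A \emph{block} is a subset of $\mathcal X$ which is a connected open subset of the smooth locus of a real algebraic set of the same dimension. There are $C,\theta>0$ such that, for all $\lambda\geq1/\theta$ and $T\geq1$, the points of $\mathcal X$ within $C^{-1}T^{-\lambda}$ of a rational point of height at most $T$ all lie within $T^{-\theta\lambda}$ of a union of at most $CT^\eta$ blocks.

\begin{lemma}\label{lem-count}
For every $\eta>0$ there is $\lambda\geq1$ such that, uniformly in $n\in\R^r\setminus\{0\}$ and in intervals of length $T\geq1$, the $M$ in the interval with $|n\cdot w(M)|\leq T^{-\lambda}|n|$ are covered by $O(T^\eta)$ unit intervals.
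\end{lemma}
\begin{proof}
We may assume that $T$ is large. Let $\mathcal A$ be the set of exponent vectors $a$, defined by $q_i(M)=p_i^{a_i}$, which arise from such $M$. Any one coordinate of $a$ determines $M$ up to $O(1)$, so it suffices to bound $|\mathcal A|$. For $a^1,\ldots,a^r\in\R^r$ and a permutation $\sigma$ put
\[L_\sigma=\sum_ia_i^{\sigma(i)}\log p_i,\qquad\Delta=\sum_\sigma\operatorname{sgn}(\sigma)\exp(L_{\mathrm{id}}-L_\sigma).\]
On $\mathcal A^r$ we have $|L_{\mathrm{id}}-L_\sigma|\leq C$. Moreover $\Delta$ is the determinant of the $r$ corresponding vectors $w(M)$ divided by its diagonal term, so $\Delta\ll T^{-\lambda}$. Translating $\mathcal A$ changes neither fact, so we may assume that its elements have size $O(T)$.

Apply Habegger's theorem to the graph of $\Delta$ over the region $\max_\sigma|L_{\mathrm{id}}-L_\sigma|\leq C$, and to the integer points $(a^1,\ldots,a^r,0)$. For large $\lambda$, all points of the graph above $\mathcal A^r$ lie within $T^{-\theta\lambda/2}$ of $O(T^\eta)$ blocks.

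On each block some $L_\sigma-L_{\sigma'}$ with $\sigma\neq\sigma'$ is constant. Otherwise the block contains an algebraic arc on which none is constant. The functions $\exp(L_{\mathrm{id}}-L_\sigma)$ would then be linearly independent over the algebraic functions on that arc \cite{Ax}, whereas $\Delta$ is algebraic there.

By Baker's theorem \cite{Ba}, $|\sum b_i\log p_i|\geq T^{-C}$ for non-zero $b\in\Z^r$ of size $O(T)$. So if $\lambda$ is large, all tuples near a given block share the values of the integers $a_i^{\sigma(i)}-a_i^{\sigma'(i)}$. There are $O(|\mathcal A|^{r-1})$ such tuples. Hence $|\mathcal A|^r\ll T^\eta|\mathcal A|^{r-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-local}(1) and (2)]
Let $\xi$ witness that $M$ is $k$-sparse, with $k$ large. Let $n_{i,a}$ be the nearest integer to $p_i^ae^{-M}\xi_i$, and let $n_i$ be its value when $p_i^a=q_i(M)$. Then $|n|\asymp e^k$ and $|n\cdot w(M)|\ll1$. The integer $n_{i,a+1}-p_in_{i,a}$ has size at most $p_i$, and it vanishes if $\norm{p_i^ae^{-M}\xi_i}<1/2p_i$. So $n_i$ is a sum of $O(\epsilon k)$ terms $dp_i^l$ with $|d|\leq p_i$ and $0\leq l\ll k$. This leaves $O(e^{\epsilon'k})$ possibilities for $n$, independently of $M$, where $\epsilon'\to0$ as $\epsilon\to0$.

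Take $\lambda$ from Lemma~\ref{lem-count} for the exponent $\eta/2$. In an interval of length $T\leq e^{k/2\lambda}$, the $k$-sparse levels are covered by $O(e^{\epsilon'k}T^{\eta/2})$ unit intervals. Put $W=4r\lceil2\lambda\log 2X\rceil$ and then take $\epsilon$ small. The choice $T=2X$ gives (1). The choice $T=e^{k/50r\lambda}\leq X^{1/2}$ gives (2).
\end{proof}

\section{The slicing estimate}\label{sec-slice}
\begin{proof}[Proof of Lemma~\ref{lem-slice}]
Since $\log p_i/\log p_{i'}$ is irrational, $\mathcal G$ projects onto each two-dimensional coordinate torus. Its Lie algebra therefore contains a vector $v$ with distinct coordinates. For $1\leq d\leq r$ put
\[H_d=\Big\{\xi\in\R^r:\sum_i\xi_iv_i^l=0\text{ for }0\leq l<d\Big\},\]
so that $H_1=H$ and $H_r=\{0\}$. Let $F^g_k(\xi)=\prod\tilde m_i(e^\lambda\xi_i)$, the product being over all $i$ and all $\lambda\in[-k,0)$ congruent to $g_i$. Define
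\[S_d(k)=\{\xi:|\xi|\leq e^k,\ \dist(\xi,H_d)\leq1\},\qquad I_d(g,k)=\int_{S_d(k)}F^g_k.\]
Majorising the event in the lemma by a function with Fourier support in $S_1(k)$ bounds its probability by $O(e^{-(r-1)k}I_1(g,k))$. It is therefore enough to prove that the numbers
\[e_d=\limsup_{k\to\infty}\frac1k\log\sup_gI_d(g,k)\in[0,r]\]
all vanish. We need three facts.

First, $F^g_k$ is non-negative and is the Fourier transform of a positive measure. So its integral over any translate of a bounded dilate of $S_d(k)$ is $O(I_d(g,k))$. To see this, test against translates of the convolution square of the indicator function of $\frac12S_d(k)$.

Secondly, $F^g_{k+k'}(\xi)=F^g_k(\xi)F^{g+k}_{k'}(e^{-k}\xi)$, where $g+k$ denotes the diagonal translate. The function $F^{g+k}_{k'}$ has bounded Fourier support, so its maximum on a unit cube is bounded by its integral against a rapidly decaying weight centred there. Cutting into cubes of side $e^k$ and using the first fact, we obtain for $d'\geq d$
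\begin{equation}\label{eq-sub}
\int_{\xi\in S_d(k+k'),\ \dist(\xi,H_{d'})\leq e^k}F^g_{k+k'}\ll I_d(g,k)\,I_{d'}(g+k,k').
\end{equation}
With $d'=d$, this and the unique ergodicity of the diagonal flow on $\mathcal G$ give
\begin{equation}\label{eq-erg}
e_d\leq\frac1k\int_{\mathcal G}\log(CI_d(g,k))\td g\leq\frac1k\log\int_{\mathcal G}CI_d(g,k)\td g\qquad(k\geq1).
\end{equation}

Thirdly, a product of $n$ consecutive factors $\tilde m_i(p_i^at)$ has mean $\theta_i^n$ over a period. Hence $F^g_k$ has integral $O(e^{\gamma k})$ over any ball of radius $O(e^k)$.

Clearly $e_r=0$. Suppose that $e_{d+1}=0$. By \eqref{eq-sub}, the part of $I_d(g,k)$ with $\dist(\xi,H_{d+1})\leq e^{\gamma k}$ is at most $e^{\gamma e_dk+o(k)}$. We average the other part over the points $g+sv$ with $0\leq s\leq1$. After the substitution $\xi_i=e^{-sv_i}\zeta_i$, the integrand is at most the product of the $\tilde m_i(e^\lambda\zeta_i)$ over $\lambda\in[C-k,-C)$ congruent to $g_i$. This does not depend on $s$, and has integral $O(e^{\gamma k})$ over $|\zeta|\ll e^k$.

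For fixed $\zeta$ put $f(s)=\sum\zeta_ie^{-sv_i}$. A value of $s$ contributes only if $|f^{(d-1)}(s)|\ll1$ and $|f^{(d)}(s)|\gg e^{\gamma k}$. A non-zero real exponential sum with $r$ terms has fewer than $r$ zeros, so $f^{(d-1)}$ is monotone on each of at most $r$ intervals. The contributing $s$ thus have measure $O(e^{-\gamma k})$, and the average is $O(1)$. Now \eqref{eq-erg} gives $e_d\leq\gamma e_d$, so $e_d=0$.
\end{proof}

\section{Additive bases}\label{sec-add}
Keevash \cite{Ke} proved that, given any $2(p-1)$ bases of $\F_p^d$, every vector is a subset sum of their multiset union. (This was also proved by Zhou, and earlier by Y.~Yu for $p=3$.) We use it as follows.

Call a finite family of vectors \emph{$p$-rich} if removing any $t$ of them lowers the rank by at most $t/2p$. A family of rank at most $d$, with $d\geq1$, can be made $p$-rich by deleting fewer than $2pd$ vectors: keep deleting sets which violate the condition. A family of rank $0$ is already $p$-rich. By Edmonds' base packing theorem \cite{Ed}, a $p$-rich family contains $2p$ disjoint bases of its span. So by Keevash's theorem, \emph{the subset sums of a $p$-rich family over $\F_p$ fill its span}.

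\begin{proof}[Proof of Proposition~\ref{prop-lin}]
Split the multiples of $W$ in $[0,N-2W]$ which are not bad into maximal runs $M',M'+W,\ldots,M$. Let $E\subset J$ consist of the slots whose level lies in none of the intervals $[M',M-W]$. By Proposition~\ref{prop-local}(1) we have $|E|\leq X^{2\eta}$.

Every $y\in\T^J$ is matched on $J\setminus E$ by some $|x|\leq e^N/X$. Indeed, treat the runs from the top down. At each run apply Proposition~\ref{prop-local}(3), with $k=W/4r$, to the current error in the target, set to zero above level $M-W$. Later corrections change the slots already treated by $O(e^{-W})$ in total.

Fix a prime $P\geq5\max p_i$ and identify $\F_P$ with $P^{-1}\Z/\Z$. Let $S$ be the set of $y\in\F_P^J$ for which some $|x|\leq e^N/X$ satisfies
\[\norm{x/q_j-y_j}\leq(h-\tfrac38)/p+1/P\qquad\text{for all }j\in J.\]
Then $S$ projects onto $\F_P^{J\setminus E}$, so it has density $\alpha\geq P^{-|E|}$. By the Kelley--Meka theorem \cite{KM} (see \cite[Theorem 6]{BS}), $S+S$ contains a proportion at least $1-\alpha/2$ of a coset of some subspace $V$ of codimension $O(\log^9(2/\alpha))$. Since $S$ has density at least $\alpha$ on some coset of $V$, the set $S+S+S$ contains a full coset $y^0+V$.

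Delete a set $Z$ of at most $X^{20\eta}$ slots so that the remaining coordinate vectors form a $P$-rich family in $\F_P^J/V$. Every vector supported off $Z$ is then congruent modulo $V$ to a vector with entries in $\{0,1/P\}$. So any $y\in\T^J$ agreeing with $y^0$ on $Z$ is within $2/P$, in each coordinate, of a point of $S+S+S$. Adding the three corresponding values of $x$ gives an error of at most $3(h-\frac38)/p+5/P\leq3h/p$.
\end{proof}

We shall also need a version in which the coefficients come from a Cantor set. Let $K_p$ be the set of finite sums of distinct negative powers of $p$.

\begin{lemma}\label{lem-cantor}
Let $a_1,\ldots,a_n\in\Z^R$ be $p$-rich over $\Q$. Every element of
\[\Gamma=\Big\{\sum t_ja_j:t_j\in\Z[1/p]\Big\}\subset\T^R\]
has the form $\sum\kappa_ja_j$ with all $\kappa_j\in K_p$.
\end{lemma}
\begin{proof}
For $e\in\{0,1,\ldots,\infty\}^n$ let $\Gamma_e$ be the group generated by the $p^{-l}a_j$ with $1\leq l\leq e_j$. Call $e$ admissible if the finite subset sums of these generators fill $\Gamma_e$. The zero vector is admissible, and so is the supremum of any chain of admissible vectors. Let $e$ be a maximal admissible vector, and suppose that $J=\{j:e_j<\infty\}$ is non-empty.

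Removing the $a_j$ with $j\in J$ lowers the rank by some $d\leq|J|/2p$. The quotient $\Gamma/\Gamma_e$ is isomorphic to $(\Z[1/p]/\Z)^d$. The elements $p^{-e_j-1}a_j$ with $j\in J$ lie in its $p$-torsion subgroup, which is $\F_p^d$. As $|J|\geq2pd$, some non-empty subfamily of them is $p$-rich, and its subset sums form a group. Increasing $e_j$ by $1$ on this subfamily gives a larger admissible vector, a contradiction.
\end{proof}

\section{Resonances}\label{sec-res}
Let $S=\{\infty,p_1,\ldots,p_r\}$. Evertse \cite[Theorem 2]{Ev} deduced from the subspace theorem that, for $\nu\in S$, $\varepsilon>0$, and integers $t_1,\ldots,t_n$ with no vanishing non-empty subsum,
\begin{equation}\label{eq-ev}
|t_1+\cdots+t_n|_\nu\prod_l\prod_{\nu'\in S}|t_l|_{\nu'}\gg_{n,\varepsilon}\max_l|t_l|_\nu\,\big(\max_l|t_l|\big)^{-\varepsilon}.
\end{equation}

\begin{lemma}\label{lem-res}
There is a power of two $B\geq4$ such that the following hold for every $\Lambda$ and all $k$ sufficiently large in terms of $\Lambda$.
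\begin{enumerate}
\item There is no $k$-resonance at any $u\in[Bk,\Lambda k]$.
\item Let $u_1,\ldots,u_s$ have mutual distances in $[Bk,\Lambda k]$. Take a non-empty linearly independent set of $k$-resonances at $u_1$, and one $k$-resonance at each of $u_2,\ldots,u_s$. There are at most $r-1$ vectors in all. They are linearly independent, and remain so if each resonance at $u_l$ is moved by at most $e^{-u_l-Bk/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $C$ depends only on $r$. Consider at most $r!$ terms $m\prod p_i^{-a_i}$, with integers $0<|m|\leq e^{3rk}$, whose exponent vectors $a$ are within $O(\Lambda k)$ of each other. Clear denominators and apply \eqref{eq-ev} with $\varepsilon$ small in terms of $\Lambda$. This shows that, if no subsum vanishes, then the sum is at least $e^{-Ck}$ times the largest term at every $\nu\in S$.

Apply this to all but one term of a minimal vanishing subsum. The terms of that subsum have $p_i$-adic sizes within a factor $e^{Ck}$ of each other. So they are \emph{close}, meaning that $|a_i-a_i'|\log p_i\leq Ck$ for all $i$.

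Now suppose that the terms are grouped into classes, and that terms in different classes are never close. Removing minimal vanishing subsums does not change the sum of any class. Hence
\begin{equation}\label{eq-class}
|\text{total}|\geq e^{-Ck}\max|\text{sum of a class}|.
\end{equation}

A $k$-resonance at $u$ has coordinates $v_i=m_ip_i^{-a_i(u)}$, where $a_i(u)=\lfloor(u+2k)/\log p_i\rfloor$ and $|m_i|\leq e^{3k}$. If $Bk\leq u\leq\Lambda k$ and $B$ is large, then no two of these are close. So $|\sum v_i|\geq e^{-u-Ck}$, which proves (1).

For (2), rescale each resonance $v$ at $u$ to $w=e^uv$. Then $e^{-2k}\leq|w|_\infty\leq e^k$ and $\dist(w,H)\leq e^{-Bk/2}$. Let $\omega$ be the wedge product of the vectors at $u_1$. Considering denominators gives $|\omega|\geq e^{-2rk}$. We add the other vectors one at a time.

Suppose that the current product $\omega$ has degree $d$ and $|\omega|\geq e^{-Ck}$. It lies within $O(e^{rk-Bk/2})$ of $\bigwedge^dH$. For large $B$ this forces $d\leq r-1$. Since forgetting any one coordinate is injective on $H$, for each $i$ there is also a set $I\not\ni i$ with $|\omega_I|\gg|\omega|$.

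Let $w$ be the next vector, located at $u$, and choose $i$ with $|w_i|\geq e^{-2k}$. Then
\[(\omega\wedge w)_{I\cup\{i\}}=\sum_{i'\in I\cup\{i\}}\pm\,\omega_{(I\cup\{i\})\setminus\{i'\}}\,w_{i'}.\]
Expand the minors, remove the common scaling factor, and classify the terms by $i'$. The exponent of $p_{i'}$ is $a_{i'}(u)$ in the class $i'$. In every other class it is $a_{i'}(u_l)$ for some earlier $u_l$. So terms in different classes are not close, and \eqref{eq-class} gives $|\omega\wedge w|\geq e^{-Ck}$, with a larger $C$.

There are at most $r$ steps, so all constants depend only on $r$, and we choose $B$ larger than all of them. The permitted perturbations change the final product by $O(e^{rk-Bk/2})$, so it stays non-zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-safe}]
The interval $[X,2X)$ is safe by Lemma~\ref{lem-res}(1). Let $I$ be safe. For its parts we need only consider the $O(\log Q)$ scales $k\in[|I|/Q^3,|I|/Q^2)$. For each of these, Lemma~\ref{lem-res}(2) shows that the points within $Ak$ of $I$ which carry a $k$-resonance lie in $r-1$ intervals of length $2Bk$. The points of $I$ exposed at scale $k$ therefore lie in $r-1$ intervals of length $(A+2B)k$. This is at most $|I|/Q$ if $Q\geq A+2B$. So only $O(\log Q)$ of the $Q$ parts fail to be safe.
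\end{proof}

We can now show that a well-separated set of levels supports few relations. Let $\ell\in[X^{1/5},X^{1/4}]$ be a power of $2$, and let $U$ be a finite set of reals. A \emph{relation} on $U$ is a non-zero integer vector $(\xi_{u,i})_{u\in U,\,i\leq r}$ with
\[\sum|\xi_{u,i}|\leq e^{7\ell}\qquad\text{and}\qquad\Big|\sum\frac{\xi_{u,i}}{q_i(u+\ell)}\Big|\leq e^{7\ell-M}.\]
The least $u$ at which a relation has a non-zero coefficient is called a \emph{pivot}.

\begin{lemma}\label{lem-pivot}
For every $\delta>0$ there is $A$ with the following property. Suppose that $M\in[X,2X]$ is not exposed at any scale $k\geq X^{1/2}/A$, and that $U\subset[A\ell,M-X^{1/2}]$ is $A\ell$-separated. Then at most $\delta|U|$ points of $U$ are pivots.
\end{lemma}
\begin{proof}
Let $L$ be a large integer, and put $A=16B^{2L}$ and $k_m=16\ell B^m$. Call $m$ \emph{quiet} for $u\in U$ if $U$ misses $(u+k_m,u+k_{m+1}]$. The $t$th \emph{band} consists of the $m$ with $tL\leq m<(t+1)L$. It is \emph{busy} for $u$ if at least $2^{-r}L$ of its members are not quiet for $u$. Every member of band $0$ is quiet for every $u$.

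Suppose that $m$ is quiet for $u$ and that $u+k_{m+1}\leq M$. Given a relation with pivot in $[u,u+k_m]$, define its \emph{prefix} $v$ by
\[v_i=\sum_{u'\leq u+k_m}\xi_{u',i}/q_i(u'+\ell).\]
This is non-zero, because $U$ is well separated and so a non-zero term at the pivot dominates all later terms. The omitted terms have total size at most $e^{7\ell-u-Bk_m}$. Hence $v$ is a $k_m$-resonance at $u$.

\emph{Every pivot has a busy band.} Let $u$ be a pivot, and let $t$ be maximal with $k_{(t+1)L}\leq\min(u,M-u)$. For $m$ in band $t$ we have $Bk_m\leq\min(u,M-u)\leq Ak_m$. If such an $m$ were quiet, there would be a $k_m$-resonance at $u$. This contradicts Lemma~\ref{lem-res}(1) if $u\leq M-u$, and the hypothesis on $M$ otherwise. So band $t$ is busy. Let $t(u)\in[1,t]$ be the first busy band for $u$.

\emph{An interval of length $k_{(t+1)L}$ contains fewer than $2^r$ pivots with $t(u)=t$.} Suppose that it contains $2^r$, and fix a relation for each. Every band before the $t$th contains an $m$ which is quiet for all of them; choose one in each band. At such an $m$ the pivots fall into clusters of diameter at most $k_m$, more than $Bk_m$ apart. The \emph{rank} of a cluster is the dimension spanned by the prefixes of its relations, formed at its least point.

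In band $0$ the clusters are singletons of rank $1$. Suppose that, on passing to the next chosen $m$, some $s$ clusters merge, the largest of their ranks being $\rho$. The new prefixes are perturbations of the old ones of the size allowed in Lemma~\ref{lem-res}(2), which we apply with $\Lambda=A$. So the new rank is at least $\rho+s-1$. Since $s2^{\rho-1}\leq2^{\rho+s-2}$, induction shows that a cluster of rank $\rho$ has at most $2^{\rho-1}$ points. Finally, apply Lemma~\ref{lem-res}(2) to all $s$ clusters in band $t-1$. It gives $\rho+s-1\leq r-1$, so there are at most $2^{r-2}$ pivots in all. This is a contradiction.

\emph{Counting.} For each $t$ partition $\R$ into intervals of length $k_{tL}$, these partitions being nested. The intervals which meet $U$ form a forest with $|U|$ leaves. Suppose that band $t$ is busy for $u$. An interval of length $k_{tL}$ meets at most two of the ranges $(u+k_m,u+k_{m+1}]$ with $m$ in that band. So either the interval of length $k_{(t+1)L}$ containing $u$, or the next one, has at least $2^{-r-2}L$ children. Assign each pivot $u$ to such an interval, with $t=t(u)$. Each interval receives fewer than $2^{r+1}$ pivots, and the forest has at most $|U|/(2^{-r-2}L-1)$ vertices with this many children. Taking $L$ large completes the proof.
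\end{proof}

\section{Matching a small set of slots}\label{sec-few}
\begin{proof}[Proof of Proposition~\ref{prop-few}]
Take $A$ from Lemma~\ref{lem-pivot} with $\delta=(64r\sum p_i)^{-1}$. Set the target to zero off $Z$, and take $z$ as in \eqref{eq-round}. Since $h\geq2$ and $p\geq17$, we have $\frac1{2p}+\frac1{p-1}\leq(h-\frac38)/p$. It is therefore enough to find an integer $|x|\leq e^M/X$ with
\begin{equation}\label{eq-aim}
\norm{(x-z_i)/q_j}\leq\frac1{p_i-1}+O(1/X)\qquad\text{for all }j=(i,a)\in Z.
\end{equation}

We keep the slots partitioned into \emph{cells}. A cell $c$ has a position $u_c\in[0,M-X^{1/2}]$, and its slots have levels in $[u_c,u_c+\ell]$. Initially each slot is a cell, placed at its own level, and $\ell$ is the least power of $2$ which is $\geq X^{1/5}$. Put $q_{c,i}=q_i(u_c+\ell)$. A cell is \emph{isolated} if no other cell has position within $3rA\ell$ of it. Given $n\geq1$ cells, we reduce to a problem with fewer cells in one of three ways.

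\emph{Case 1: at least $\delta n$ cells are not isolated.} Merge at least $\delta n/3$ disjoint pairs of nearby cells, and multiply $\ell$ by a power of $2$ between $4rA$ and $8rA$. This case occurs $O(\eta_0\log X)$ times in all. We take $\eta_0\leq1/6$ so small that $\ell$ never exceeds $X^{1/4}$.

\emph{Case 2: some isolated cell $c$ has $u_c\leq A\ell$.} Let $x'$ solve the problem for the other cells. By the Chinese remainder theorem there is an integer $x''\ll e^{r(A+1)\ell}$ with $x'+x''\equiv z_i\pmod{q_{c,i}}$ for all $i$. Adding $x''$ changes the other slots by $O(e^{-\ell})$.

\emph{Case 3: neither of these holds.} Let $d=rn+1$. Consider the lattice of points $(x,s)\in\Z\times\R^{rn}$ with $s_{c,i}\equiv x/q_{c,i}\pmod1$, under the norm $\max(e^{-M}|x|,|s|_\infty)$. Its dual consists of the $(\vartheta,\xi)\in\R\times\Z^{rn}$ with $\vartheta+\sum\xi_{c,i}/q_{c,i}\in\Z$, under the norm $e^M|\vartheta|+|\xi|_1$. Let $R$ be the number of successive minima of the dual which are at most $e^{5\ell}$.

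Taking combinations with coefficients in $[0,e^\ell]$, we get at least $e^{R\ell}$ dual vectors of norm at most $\frac12e^{7\ell}$. Their $\xi$-parts are distinct. Suppose that two of these agree on all non-isolated cells. Their difference $\xi$ is supported at positions above $A\ell$, so $|\sum\xi_{c,i}/q_{c,i}|<1/2$. It is therefore a relation on the positions of the isolated cells. Thus each of our vectors is determined by its entries at the non-isolated cells and the pivots. By Lemma~\ref{lem-pivot} there are at most $2r\delta n$ such entries, each taking at most $e^{8\ell}$ values. Hence $R\leq16r\delta n$.

By Mahler's transference theorem \cite[Chapter VIII]{Ca}, the $(d-R)$th minimum of the lattice times the $(R+1)$th minimum of its dual is at most $(d!)^2\leq e^\ell$. So the lattice has $d-R$ independent vectors of norm at most $e^{-4\ell}$. Their real span meets $\{x=0\}$ in a space of dimension at least $rn-R$, each point of which is within $e^{-3\ell}$ of the lattice. Taking the closure in $\T^{rn}$, we obtain vectors $a_{c,i}\in\Z^R$ with the following property. If $s\in\T^{rn}$ and $\sum s_{c,i}a_{c,i}=0$ in $\T^R$, then
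\begin{equation}\label{eq-torus}
\norm{x''/q_{c,i}-s_{c,i}}\leq e^{-3\ell}\text{ for all }c,i,\quad\text{for some integer }|x''|\leq e^{M-3\ell}.
\end{equation}

For each $i$, delete at most $2p_iR$ pairs $(c,i)$ so that the remaining $a_{c,i}$ are $p_i$-rich. At most $n/2$ pairs are deleted in all, so their slots occupy fewer than $n$ cells. Let the integer $x'$ solve the problem for these slots. By Lemma~\ref{lem-cantor} there are $\kappa_{c,i}\in K_{p_i}$ such that the vector with
\[s_{c,i}=(z_i-x')/q_{c,i}+\kappa_{c,i}\]
on the remaining pairs, and $s_{c,i}=0$ on the deleted ones, satisfies $\sum_cs_{c,i}a_{c,i}=0$ for each $i$. Take $x''$ from \eqref{eq-torus} and put $x=x'+x''$.

A base $p_i$ slot $j$ in the cell $c$ has $q_j\mid q_{c,i}$ and $q_{c,i}/q_j\ll e^\ell$. So the slots of the deleted pairs change by $O(e^{-\ell})$. At the others, $(x-z_i)/q_j$ is within $O(e^{-\ell})$ of $K_{p_i}\subset[0,\frac1{p_i-1}]$ modulo $1$.

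There are at most $|Z|$ reductions in all. Each contributes at most $e^{M-3X^{1/5}}$ to $|x|$ and $O(e^{-X^{1/5}})$ to the errors. This proves \eqref{eq-aim}.
\end{proof}

This completes the proof of Theorem~\ref{th-main}.

\section{Possible improvements}\label{sec-imp}
The proof gives a suitable $n$ with $X-O(1)\leq\log n\leq2X+O(1)$ for every large $X$. It gives no bound for the first such $n$, since \eqref{eq-ev} is ineffective.

Independence of the $1/\log p_i$ was used only to arrange \eqref{eq-top}, a statement about boundedly many leading digits. The main obstacle to composite bases is Lemma~\ref{lem-cantor}, which would require an additive basis theorem for $(\Z/g\Z)^d$. Removing the factor $8$ altogether seems to need a different idea, because the method adds solutions together and so needs room in the digits. For Graham's problem the left side of \eqref{eq-cond} is $0.974\ldots$, and there is no such room.

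\appendix
\section{Almost all tuples are independent}\label{app}
The Waldschmidt--Masser theorem (see \cite{Da}) states the following. If an $m\times n$ matrix of logarithms of algebraic numbers has rank less than $mn/(m+n)$, then after invertible rational row and column operations it has a zero block of size $m'\times n'$ with $m'/m+n'/n>1$.

\begin{lemma}
A $d$-dimensional $\Q$-subspace of $\R$ contains at most $d^2-d+1$ of the numbers $1/\log p$ with $p$ prime.
\end{lemma}
\begin{proof}
Take any finite set of at least two such primes. Among its non-empty subsets, with $m+1$ primes and span of dimension $n$, choose one which maximises $m/n$. It suffices to show that $m\leq n(n-1)$.

Write $1/\log p=l_p\cdot\alpha$, where $l_p\in\Q^n$ and $\alpha$ is a basis of the span. Fix one prime $p_0$ of the subset. The $m\times n$ matrix with rows $l_p\log p-l_{p_0}\log p_0$ annihilates $\alpha$. If $m>n(n-1)$, then its rank is at most $n-1<mn/(m+n)$. So there are an $m'$-dimensional space of rational vectors $(c_p)$ with $\sum c_p=0$, and an $n'$-dimensional space of $w\in\Q^n$, such that $\sum c_p(l_p\cdot w)\log p=0$.

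By unique factorisation, $c_p(l_p\cdot w)=0$ for every $p$. The vectors $(c_p)$ together involve at least $m'+1$ primes, and the corresponding $l_p$ span a space of dimension at most $n-n'$. Maximality gives $m'/(n-n')\leq m/n$, contradicting $m'/m+n'/n>1$.
\end{proof}

With $d=r-1$, this leaves at most $(r-2)^2$ primes besides $p_1,\ldots,p_{r-1}$, as claimed in the introduction.

\end{document}
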